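\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf A Note on Scott's Direction Problem\\ in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Blokhuis--Seress conjecture for every $d\geq3$ and all large $n$: if $n$ points span $\R^d$ and no three are collinear, they determine at least $(d-1)n-d(d-2)$ directions. With collinear points allowed, we prove the asymptotically sharp bound $(1-o(1))dn$ as $d$ and $n/d$ tend to infinity.
\end{abstract}

\section{Introduction}

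Throughout, $\cP$ is a set of $n$ points in $\R^d$ or $\C^d$. It is \emph{$d$-dimensional} if no hyperplane contains it. Two distinct points $p,q$ determine the \emph{direction} spanned by $p-q$, which we view as a point of the hyperplane at infinity. We write $D(\cP)$ for the number of directions determined by $\cP$. Logarithms are natural.

In 1970, Scott \cite{Scott} asked how small $D(\cP)$ can be in the plane and in space. In 1982, Ungar \cite{Ungar} answered the planar question.

\begin{theorem}
Every $2$-dimensional set $\cP\subset\R^2$ satisfies $D(\cP)\geq2\lfloor n/2\rfloor$.
\end{theorem}

In 2002, Blokhuis and Seress \cite{BS} studied sets with no three collinear points, and proposed the following bound in every dimension.

\begin{conjecture}[\textbf{Blokhuis--Seress Conjecture}]\label{conj}
Every $d$-dimensional set $\cP\subset\R^d$ with no three collinear points satisfies $D(\cP)\geq(d-1)n-d(d-2)$.
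\end{conjecture}

This would be best possible. For even $m$, take a regular $m$-gon centred at the origin in the plane of $e_1,e_2$, and add the points $\pm e_3,\dots,\pm e_d$. These $n=m+2(d-2)$ points determine
$$m+(d-2)(m+1)+2\binom{d-2}{2}=(d-1)n-d(d-2)$$
directions. Deleting $-e_d$ loses exactly one direction.

In 2004 and 2007, Pach, Pinchasi and Sharir \cite{PPS1,PPS2} dealt with three-dimensional space.

\begin{theorem}
Every $3$-dimensional set $\cP\subset\R^3$ with $n\geq6$ satisfies $D(\cP)\geq2n-7$. If no three of its points are collinear, then $D(\cP)\geq2n-3$.
\end{theorem}

They also obtained $3n-O(1)$ in $\R^4$ when no three points are collinear. In 2025, Alon and Pinchasi \cite{AP} proved the following, which is the best bound we know of in general dimension.

\begin{theorem}\label{thm:AP}
For $d\geq2$, every $d$-dimensional set $\cP\subset\R^d$ satisfies $D(\cP)\geq dn/48$.
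\end{theorem}

Our starting point comes from another problem. In 2017, Han \cite{Han} proved the Weak Dirac Conjecture with the constant $1/3$ by averaging the following inequality, which rests on the work of Langer \cite{Langer} and Bojanowski \cite{Boj}.

\begin{theorem}[\textbf{Langer's Inequality}]\label{thm:Langer}
Let $S$ be a set of $N$ points in the complex projective plane, at most $2N/3$ of them collinear, and let $\deg(x)$ be the number of lines spanned by $S$ that contain $x$. Then
$$\sum_{x\in S}\deg(x)\geq\frac{N(N+3)}{3}.$$
\end{theorem}

In 2026, de Borbon and Panov \cite{dBP} gave a proof that works in every dimension. It puts the points in isotropic position and sums squared inner products along lines. Kroeker and Lund \cite{KL} used this method to extend Han's theorem to $\C^d$.

Applying Han's averaging to the view of $\cP$ from each of its points, we prove Conjecture~\ref{conj} for large $n$, and find the exact minimum for both parities.

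\begin{theorem}\label{thm:exact}
There is an absolute constant $c$ with the following property. Let $d\geq3$ and $n\geq\exp((\log d)^c)$. Among $d$-dimensional sets of $n$ points in $\R^d$, or in $\C^d$, with no three collinear, the minimum of $D(\cP)$ is
$$(d-1)n-d(d-2)\ \text{ for even }n,\qquad (d-1)n-(d-1)(d-2)\ \text{ for odd }n.$$
\end{theorem}

Using the isotropic form of the inequality, we also raise the constant $1/48$ in Theorem~\ref{thm:AP} to its optimal asymptotic value.

\begin{theorem}\label{thm:asym}
For every $\varepsilon>0$ there is a $C$ such that, if $d\geq C$ and $n\geq Cd$, then every $d$-dimensional set $\cP\subset\R^d$ satisfies $D(\cP)\geq(1-\varepsilon)dn$.
\end{theorem}

The condition on $n$ is needed, since the cross-polytope has $dn/2$ directions. So is the real field: the $k$-th roots of unity on the coordinate axes of $\C^d$ give $(d-1)n/2+d$ directions. We do not prove Conjecture~\ref{conj} for small $n$, and for sets with collinear triples we do not obtain the exact coefficient $d-1$ in a fixed dimension.

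\section{Proof of Theorem~\ref{thm:exact}}

Call an ordered pair $(p,q)$ of distinct points of $\cP$ a \emph{Dirac pair} if the line $pq$ lies in at least $n/12$ planes spanned by $\cP$.

\begin{lemma}\label{lem:dirac}
Let $K\geq12$. Suppose that $\cP\subset\C^d$ has no three collinear points, and that every plane misses at least $n/K$ of its points. Then there are at least $n^2/K$ Dirac pairs.
\end{lemma}

\begin{proof}
Fix $p\in\cP$. The $N=n-1$ directions from $p$ are distinct. Project them generically to a projective plane, so that the spanned lines correspond to the spanned planes through $p$. If a line contains more than $2N/3$ of the points, then each of the at least $n/K$ points off it has degree more than $2N/3$. Otherwise, by Theorem~\ref{thm:Langer}, at least $N/6$ points have degree at least $N/6$. Since $N/6\geq n/12\geq n/K$, in both cases $p$ is the first point of at least $n/K$ Dirac pairs.
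\end{proof}

We quote two results from additive combinatorics. The first is Tao's noncommutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Tao}, applied to $G^{-1}$ and $G$.

\begin{lemma}\label{lem:tao}
Let $G$ be a finite subset of a group and let $L\geq2$. Suppose that $g^{-1}h=g'^{-1}h'$ has at least $|G|^3/L$ solutions in $G$. Then there are an element $g_0$ and a finite set $H=H^{-1}$ containing the identity such that $|H^7|\leq L^{O(1)}|G|$ and $|G^{-1}\cap g_0H|\geq L^{-O(1)}|G|$.
\end{lemma}

The second combines Ruzsa's theorem on sumsets of progression-free sets \cite{Ruzsa} with the bound of Kelley and Meka \cite{KM} in Roth's theorem. It passes from $\mathbb Z$ to $\C^d$ by a Freiman isomorphism.

\begin{lemma}\label{lem:roth}
If a finite set $A\subset\C^d$ has no nontrivial three-term arithmetic progression and $|A-A|\leq L|A|$ with $L\geq3$, then $|A|\leq\exp((\log L)^{O(1)})$, with an absolute implied constant.
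\end{lemma}

A \emph{homothety} is a map $x\mapsto\lambda x+a$, where the \emph{ratio} $\lambda$ is a nonzero scalar. Parallel Dirac pairs will give many homotheties that partly preserve $\cP$. Treating such maps by commutators is an idea of Elekes \cite{Elekes}.

\begin{lemma}\label{lem:flat}
Under the hypotheses of Lemma~\ref{lem:dirac}, if $D(\cP)\leq Kn$, then $n\leq\exp((\log K)^{O(1)})$.
\end{lemma}

\begin{proof}
Write $X\lesssim X'$ for $X\leq K^{O(1)}X'$, with an absolute exponent. We may assume that $n$ exceeds a large fixed power of $K$.

By Lemma~\ref{lem:dirac}, some direction $u$, spanned by a vector $e$, is shared by at least $n/K^2$ Dirac pairs. For each of them write $q-p=\lambda e$ and put $g_{pq}(x)=(x-p)/\lambda$. This homothety sends $p$ to $0$ and $q$ to $e$. Let $G$ be the set of these maps. Since $p$ determines $q$, we have $n/K^2\leq|G|\leq n$.

The lines at infinity through $u$ partition the other directions of $\cP$. Call such a line \emph{poor} if it contains at most $24K$ of them. At most $n/24$ lines are not poor. Let $Y$ be the set of $y\notin\C e$ such that $y$ and $y-e$ span directions of $\cP$ on a common poor line. These two directions determine $y$, so $|Y|\leq24K^2n$. The planes through a line of direction $u$ have distinct lines at infinity. Hence
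\begin{equation}\label{eq:rich}
|g\cP\cap Y|\geq n/24\qquad\text{for every }g\in G.
\end{equation}

By Cauchy--Schwarz, $\sum_{g,h\in G}|g\cP\cap h\cP|\gtrsim|G|^2n$. So for $\gtrsim|G|^2$ pairs $(g,h)$, the map $f=g^{-1}h$ satisfies $|\cP\cap f\cP|\gtrsim n$. Each such $f$ gives $\gtrsim n^2$ quadruples $(x,x',fx,fx')\in\cP^4$ with $x\neq x'$, and a quadruple determines $f$. There are at most $n^3$ quadruples in all, because $fx'$ is the only other point of $\cP$ on the parallel to $xx'$ through $fx$. Thus there are $\lesssim n$ such maps $f$. By Cauchy--Schwarz again, Lemma~\ref{lem:tao} applies with $L\lesssim1$. Let $g_0$ and $H$ be as in that lemma.

By \eqref{eq:rich}, some $y\in Y$ satisfies $g^{-1}y\in\cP$ for $\gtrsim n$ maps $g\in G$ with $g^{-1}\in g_0H$. These points are distinct. Indeed, if $x=g_{pq}^{-1}y=p+\lambda y$ lies in $\cP$, then $p$ is the only other point of $\cP$ on the line $x+\C y$. Applying $g_0^{-1}$, we obtain a set $\cP'\subseteq Hy$ with no three collinear points and $|\cP'|\gtrsim n$.

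Suppose that $Z\subseteq H^6$ consists of translations parallel to one line, or of maps with a common fixed point. For any point $z$, other than that fixed point, the points $f^{-1}z$ with $f\in Z$ are distinct and collinear. At most two of them lie in $\cP'$. Counting the pairs $(f,x)\in Z\times\cP'$ according to $fx\in H^7y$ gives $|Z|(|\cP'|-1)\leq2|H^7|$. Therefore $|Z|\lesssim1$.

It follows that the maps in $H$ have $\lesssim1$ different ratios. If two of them do not commute, their commutator is a translation by some $a\neq0$. Its conjugates by $H$ are the translations by $\lambda a$, where $\lambda$ runs over the ratios, and we take these as $Z$. If $H$ is commutative, then either all ratios equal $1$, or some map has a unique fixed point, which all of $H$ must fix. In the last case we take $Z=H$.

So there is a set $A\subseteq\cP'$ with $|A|\gtrsim n$ whose points are images of $y$ under maps of $H$ with one common ratio. For two such maps, $hh'^{-1}$ is the translation by $hy-h'y$. Hence $|A-A|\leq|H^2|\lesssim|A|$. As $A$ has no three collinear points, Lemma~\ref{lem:roth} finishes the proof.
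\end{proof}

The next lemma is known. The proof is Segre's product argument, as in \cite{BK}.

\begin{lemma}\label{lem:plane}
Any $m\geq3$ points of $\C^2$, no three collinear, determine at least $m$ directions.
\end{lemma}

\begin{proof}
Otherwise $m\geq4$, there are exactly $m-1$ directions, and each of them occurs at every point. Choose homogeneous coordinates in which three of the points are the vertices of the coordinate triangle and the line at infinity is $x+y+z=0$. Label the lines through the three vertices by $y/z$, $z/x$ and $x/y$ respectively. For any point off the sides, the three lines to it have labels with product $1$.

The lines from a vertex to the other $m-3$ points are the lines to the $m-4$ directions off the sides, together with the parallel to the opposite side, whose label is $-1$. Multiplying all these labels gives $1=(-1)^3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
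The examples in the introduction attain both values. For the lower bound we work in $\C^d$ and may assume $D(\cP)\leq(d-1)n$. By Lemma~\ref{lem:flat} with $K=12d$, some plane $\pi$ contains a set $Q$ of $m>(1-\frac1{12d})n$ points of $\cP$, where $Q=\cP\cap\pi$. By Lemma~\ref{lem:plane}, at least $m$ directions are parallel to $\pi$.

Divide $\cP\setminus Q$ into classes according to the $3$-flat that a point spans with $\pi$. There are at least $d-2$ classes. Say that a class \emph{contributes} the directions, not parallel to $\pi$, that are determined inside its $3$-flat. Different classes contribute disjoint sets, each of size at least $m$.

Let $x=(a,h)$ and $x'=(a',h')$ be two points of one class, in coordinates on its $3$-flat in which $\pi$ is given by $h=0$. For $q,q'\in\pi$, the lines $xq$ and $x'q'$ are parallel exactly when
$$q'=f(q):=a'+\frac{h'}{h}(q-a).$$
A fixed point of $f$ lies on the line $xx'$, so it is not in $Q$. There are two cases.
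\begin{itemize}
\item If $h'\neq-h$, then $q,f(q),f^2(q)$ are distinct and collinear for every $q\in Q$. So the pairs $\{q,f(q)\}$ inside $Q$ are disjoint, and the class contributes at least $3m/2$ directions.
\item If $h'=-h$, then $f$ is a point reflection, and $|Q\cup f(Q)|$ is even. Counting also the direction $xx'$, the class contributes at least $m+1$ directions, and at least $m+2$ if $m$ is odd.
\end{itemize}
A class with three or more points contains a pair of the first kind.

If there are more than $d-2$ classes, or if a pair of the first kind occurs, then $D(\cP)\geq(d-\frac12)m>(d-1)n$. Hence there are exactly $d-2$ classes. Say that $j$ of them are single points and $b=d-2-j$ are pairs of the second kind, so that $n=m+2b+j$.

Modulo $\pi$, the classes span independent lines. So the directions between two classes differ from all those counted so far, and from those between any other two classes. There is at least one for any two classes, and there are at least two unless both are single points. Therefore
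$$D(\cP)\geq(d-1)m+b+2\binom b2+2bj+\binom j2=(d-1)n-d(d-2)+\frac{j(2d-3-j)}2,$$
and we may add $b$ if $m$ is odd. This proves the bound for even $n$. If $n$ is odd, then either $1\leq j\leq d-2$, or $m$ is odd and $b=d-2$. In both cases we gain at least $d-2$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:asym}}

The first lemma is the theorem on isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}. We recall its proof.

\begin{lemma}\label{lem:iso}
Let $x_p$ be finitely many nonzero vectors in $\R^s$, with weights $w_p>0$ of sum $s$. Suppose that the vectors in any subspace $U$ have total weight at most $\dim U$. Then for each $\theta>0$ there is an invertible linear map $T$ such that the unit vectors $v_p=Tx_p/|Tx_p|$ satisfy $\sum_pw_p\ip{v_p}{z}^2\leq(1+\theta)|z|^2$ for all $z$.
\end{lemma}

\begin{proof}
By Edmonds's theorem \cite{Edmonds}, $w$ is a convex combination of indicator vectors of bases. Put $S=\sum_pe^{t_p}x_px_p^{\top}$. By the Cauchy--Binet formula, $\varphi(t)=\log\det S-\sum_pw_pt_p$ is bounded below, so its gradient takes arbitrarily small values. With $T=S^{-1/2}$ we have $\sum_p(w_p+\partial\varphi/\partial t_p)\,v_pv_p^{\top}=I$, and the lemma follows.
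\end{proof}

The second lemma uses the order of $\R$. It combines a rotating projection, as in \cite{Ungar}, with a truncated count, as in Pollard's theorem on sumsets \cite{Pollard}.

\begin{lemma}\label{lem:sweep}
Let $A,B\subset\R^d$ be sets of $a$ and $b$ points, strictly separated by a hyperplane. Let $E\subseteq A\times B$ be a set of pairs whose lines contain no further point of $A\cup B$, and let $\rho(u)$ be the number of pairs in $E$ with direction $u$. For every integer $t$ with $1\leq t\leq\min(a,b)$,
$$\sum_u\min(\rho(u),t)\geq t(a+b-t)-(ab-|E|).$$
\end{lemma}

\begin{proof}
Map the points to the plane by $(x,y)$, where the affine function $x$ is negative on $A$ and positive on $B$, and $y$ is a generic linear function. The lines of $E$ still contain no further point.

For $\tau\in\R$, let $f_1(\tau)\geq\dots\geq f_a(\tau)$ be the values of $y-\tau x$ on $A$, and let $g_1(\tau)\leq\dots\leq g_b(\tau)$ be its values on $B$. Each $f_i-g_j$ is continuous and increases strictly from $-\infty$ to $\infty$, so it has a unique zero $\tau_{ij}$. Assign to the cell $(i,j)$ of an $a\times b$ table the line $y-\tau_{ij}x=f_i(\tau_{ij})$. Each line of $E$ is assigned to exactly one cell.

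If $i\leq i'$, $j\leq j'$ and $\tau_{ij}=\tau_{i'j'}$, then at this value $f_i\geq f_{i'}=g_{j'}\geq g_j=f_i$, so the two cells have the same line. Hence the lines of $E$ along a chain of cells have distinct directions. For $1\leq h\leq t$, take the chain that runs from $(h,1)$ along its row to $(h,b+1-h)$, and then along its column to $(a,b+1-h)$. These chains are disjoint and cover $t(a+b-t)$ cells. At most $ab-|E|$ of these cells carry no line of $E$, and at most $\min(\rho(u),t)$ carry a line of $E$ with direction $u$.
\end{proof}

The proof below shows that, in isotropic position, most pairs of parallel chords join the same two small clusters. Lemma~\ref{lem:sweep} can then be summed over pairs of clusters. Contracting a dense flat and clustering in isotropic position are ideas used by Dvir, Saraf and Wigderson \cite{DSW} for locally correctable codes; for the contraction see also \cite{KL}.

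\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Put $r=d+1$ and $k=n/r$. Fix $\eta=\min(\varepsilon/5,1/100)$, $\theta=\eta^6$ and $\delta=\theta^4$. Constants in $O(\cdot)$ depend only on $\eta$, and we assume that $r$ and $k$ are large in terms of $\eta$. We may assume $D(\cP)<rn$. Identify each point $p$ with the vector $(p,1)\in\R^r$, and write $|W|$ for the number of points of $\cP$ in a subspace $W$.

\medskip\noindent\emph{Step 1: removing the dense and sparse parts.}
Starting from $W_0=0$, choose $W_i\supsetneq W_{i-1}$ to maximize
$$\mu_i=\frac{|W_i|-|W_{i-1}|}{\dim W_i-\dim W_{i-1}},$$
until $\R^r$ is reached. By maximality, each $W_i$ is spanned by its points and $\mu_1\geq\mu_2\geq\cdots$. Let $F$ be the subspace reached after all steps with $\mu_i>k/\eta$, and $F'$ the one reached after all steps with $\mu_i\geq\eta k$. Then
\begin{equation}\label{eq:FF}
\dim F\leq\eta r,\qquad|F'|\geq(1-\eta)n.
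\end{equation}
Put $Q=\cP\cap(F'\setminus F)$, $m=|Q|$ and $s=\dim(F'/F)$. Fix $b_1,\dots,b_s\in Q$ forming a basis of $F'/F$.

Choose points of $\cP$ forming a basis of $\R^r/F'$ and join them to the points in $F'$. This gives $(r-\dim F')|F'|$ distinct directions outside $F'$. Joining the $b_i$ to the points in $F$ gives $s|F|$ distinct directions inside $F'$, each parallel to some $b_i$ modulo $F$. Let $D^*$ be the number of directions of $Q$ that are not parallel to any $b_i$ modulo $F$. We shall prove
\begin{equation}\label{eq:goal}
D^*\geq sm-3\eta rn.
\end{equation}
This is enough, since with \eqref{eq:FF} it gives
$$D(\cP)\geq(r-\dim F)|F'|-3\eta rn\geq(1-5\eta)rn.$$

We may assume $s>0$. Give each $p\in Q\cap(W_i\setminus W_{i-1})$ the weight $w_p=1/\mu_i$. Then $\eta/k\leq w_p\leq1/(\eta k)$, and the weights sum to $s$. If $F\subseteq U\subseteq F'$, then by maximality the points of $Q\cap U$ in $W_i\setminus W_{i-1}$ weigh at most $\dim(U\cap W_i)-\dim(U\cap W_{i-1})$. So $Q\cap U$ weighs at most $\dim(U/F)$. Lemma~\ref{lem:iso} now gives a linear map $T:F'\to\R^s$ with kernel $F$ such that the vectors $v_p=Tp/|Tp|$ satisfy, for every unit vector $z$,
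\begin{equation}\label{eq:iso}
\sum_{p\in Q}w_p\ip{v_p}{z}^2\leq1+\theta,\qquad\sum_{p\in Q}\ip{v_p}{z}^2\leq\frac{2k}{\eta}.
\end{equation}
We shall use two facts. The first follows from \eqref{eq:iso}, and the second from the eigenvalues of a $2\times2$ Gram matrix.
\begin{itemize}
\item[(A)] For a subspace of dimension at most $2$, only $O(k)$ points $p\in Q$ are such that the projection of $v_p$ on it has length at least $\delta/4$.
\item[(B)] If $|\ip{v_p}{v_q}|\leq\frac14$ and $\bar z$ is the projection of $z$ on the span of $v_p,v_q$, then $\ip{z}{v_p}^2+\ip{z}{v_q}^2\geq\frac34|\bar z|^2$.
\end{itemize}

\medskip\noindent\emph{Step 2: almost all pairs are good.}
Call $\{p,q\}\subseteq Q$ \emph{good} if $|\ip{v_p}{v_q}|\leq\frac14$, the line $pq$ contains no third point of $Q$, and $T(p-q)$ is not parallel to any $v_{b_i}$. We claim that only $O(nk)$ pairs are not good.

For the first condition this follows from (A). For the second we use the isotropic form of Langer's inequality \cite{dBP,KL}. If a line contains exactly $j\geq3$ points of $Q$, their vectors have a Gram matrix of trace $j$ and rank at most $2$. Summing over ordered pairs on the line, we get
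$$\sum_{p\neq q}\ip{v_p}{v_q}^2\geq\frac{j^2}{2}-j\geq\frac{j(j-1)}4.$$
By \eqref{eq:iso}, the left sides add up to $O(nk)$ over all lines.

Finally, suppose that the first condition holds and $T(p-q)$ is parallel to $v_{b_i}$. By (B), one of the two points, say $p$, has $\ip{v_p}{v_{b_i}}^2\geq\frac38$. By (A), this leaves $O(k)$ choices for $p$. Then $v_q$ lies in the span of $v_p$ and $v_{b_i}$, which leaves $O(k)$ choices for $q$. The total is $O(sk^2)=O(nk)$.

\medskip\noindent\emph{Step 3: parallel pairs are usually close.}
Call two parallel good pairs \emph{aligned} if they can be labelled $\{p,q\}$ and $\{p',q'\}$ so that, for one sign $\sigma=\pm1$,
$$|v_p-\sigma v_{p'}|\leq\delta\quad\text{and}\quad|v_q-\sigma v_{q'}|\leq\delta.$$
We claim that there are only $O(nk^2)$ ways to choose two parallel good pairs that are not aligned.

Given two parallel good pairs, the unit vector $z$ along $T(p-q)$ lies in the span of $v_p,v_q$ and in the span of $v_{p'},v_{q'}$. Applying (B) twice, we can label the points so that $\ip{v_{p'}}{z}^2\geq\frac38$, and then so that $\ip{v_p}{v_{p'}}^2\geq\frac9{64}$. By (A), there are $O(nk)$ choices for $(p,p')$.

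Write $p-q=\lambda(p'-q')$. Let $\sigma$ be the sign of $\lambda$, and let $U$ be the span of $v_p,v_{p'}$. Then $Tq-\lambda Tq'\in U$. Suppose that the projections of $v_q$ and $v_{q'}$ on $U$ are both shorter than $\delta/4$. Then the components of $v_q$ and $\sigma v_{q'}$ orthogonal to $U$ are positive multiples of one unit vector. This vector is within $\delta/2$ of each of them, so $|v_q-\sigma v_{q'}|\leq\delta$. Otherwise, by (A), one of $q,q'$ is among $O(k)$ points. It determines the other, because the pairs are parallel and their lines contain no third point.

Thus $|v_q-\sigma v_{q'}|\leq\delta$ with $O(nk^2)$ exceptions. When this inequality holds, (A) leaves $O(nk)$ choices for $(q,q')$. The same argument, with the two ends exchanged, then gives $|v_p-\sigma v_{p'}|\leq\delta$ with $O(nk^2)$ further exceptions. This proves the claim.

\medskip\noindent\emph{Step 4: clusters.}
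Give $Q$ the pseudometric $\min(|v_p-v_q|,|v_p+v_q|)$. By \eqref{eq:iso}, a ball of radius $\theta$ has at most $4k/\eta$ points and weight at most $1/(1-\theta)$.

Start with $R=Q$. Suppose that some $c\in R$ has at least $\theta k$ points of $R$ within distance $\delta$. Let $B_j$ be the set of points of $R$ within distance $j\delta$ of $c$. Since $(4\eta^{-1}\theta^{-2}+2)\delta\leq\theta$, there is a $j\geq1$ with $(j+1)\delta\leq\theta$ and $|B_{j+1}\setminus B_j|\leq\theta^2k$. Declare $B_j$ a \emph{cluster} with centre $c$, and remove $B_{j+1}$ from $R$. Repeat while possible.

We obtain clusters $C_1,\dots,C_N$ with centres $c_1,\dots,c_N$. Each has at least $\theta k$ points and radius at most $\theta$. Points in different clusters are more than $\delta$ apart. At most $\theta n$ removed points belong to no cluster.

The final set $R$ has fewer than $2\sqrt\theta\,n$ points. Otherwise, by Step 2, it contains $M\geq\frac32\theta n^2$ good pairs. Each is aligned with fewer than $\theta k$ good pairs in $R$, itself included, since such a pair is determined by one endpoint. By Step 3 and Cauchy--Schwarz,
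$$D(\cP)\geq\frac{M^2}{\theta kM+O(nk^2)}\geq\frac{2M}{3\theta k}\geq rn,$$
contrary to our assumption.

So at most $3\eta^3n$ points of $Q$ lie in no cluster, and they weigh at most $3\eta^2r$. Therefore
\begin{equation}\label{eq:clusters}
\sum_i|C_i|\geq m-\eta n,\qquad N\geq(1-\theta)(s-3\eta^2r)\geq s-\eta r.
\end{equation}

\medskip\noindent\emph{Step 5: counting.}
Put $t=\lfloor\theta^2k\rfloor$. For $\alpha=\pm1$, let $C_i^\alpha$ be the set of $p\in C_i$ with $|v_p-\alpha v_{c_i}|\leq\theta$. These two sets partition $C_i$.

For each $i<j$ we choose one or two \emph{blocks}. The first is $C_i^\alpha\times C_j^\beta$, formed by the larger part of each cluster. The second is $C_i^\alpha\times C_j^{-\beta}$ if $|C_j^{-\beta}|\geq t$. Failing that, it is $C_i^{-\alpha}\times C_j^\beta$ if $|C_i^{-\alpha}|\geq t$. Otherwise there is no second block. Both sides of every block have at least $t$ points, and the blocks $A\times B$ chosen for $i<j$ satisfy
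\begin{equation}\label{eq:blocks}
\sum(|A|+|B|-t)\geq|C_i|+|C_j|-3t\geq(1-2\theta)(|C_i|+|C_j|).
\end{equation}
Good pairs in different blocks are never aligned. Indeed, aligned pairs join the same two clusters and have the same product of signs, while the two blocks for $i<j$ have opposite products.

For a block $X=A\times B$, let $e_X$ be the number of its pairs that are not good, and let $\rho_X(u)$ be the number of its good pairs with direction $u$. Put $x_X(u)=\min(\rho_X(u)/t,1)$. Then
\begin{equation}\label{eq:oneblock}
\sum_ux_X(u)\geq|A|+|B|-t-\frac{e_X}{t}.
\end{equation}
To see this, write $X=C_i^\alpha\times C_j^\beta$. If $|\ip{v_{c_i}}{v_{c_j}}|\leq\frac12$, then the linear function $p\mapsto\ip{Tp}{\alpha v_{c_i}-\beta v_{c_j}}$ is positive on $A$ and negative on $B$, so Lemma~\ref{lem:sweep} applies. Otherwise no pair of $X$ is good, and the right side equals $-(|A|-t)(|B|-t)/t\leq0$.

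Any numbers $x_X\in[0,1]$ satisfy $\sum_X x_X-\sum_{\{X,X'\}}x_Xx_{X'}\leq1$, where the second sum is over pairs of different blocks. We sum this over the directions of good pairs, all of which are counted by $D^*$. By Steps 2 and 3,
$$\sum_X\frac{e_X}t=O(n),\qquad\sum_u\sum_{\{X,X'\}}x_X(u)x_{X'}(u)\leq\frac{O(nk^2)}{t^2}=O(n).$$
Hence \eqref{eq:oneblock}, \eqref{eq:blocks} and \eqref{eq:clusters} give
$$D^*\geq(1-2\theta)(N-1)\sum_i|C_i|-O(n)\geq sm-3\eta rn.$$
This is \eqref{eq:goal}, and the theorem follows.
\end{proof}

\end{document}
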